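# Stable partitions with Plateau singularities are L¹-local minimizers in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fischer, Hensel, Laux and Simon proved that planar partitions with straight interfaces and balanced triple junctions are L¹-local minimizers of interface length. We prove a second-variation criterion for L¹-local minimality in every dimension. It allows curved interfaces, volume constraints, and tetrahedral and higher singularities of class only $C^{1,\alpha}$, and it gives a quadratic stability inequality. For flat partitions we prove local minimality in every dimension without any nondegeneracy assumption. In the plane we find a necessary and sufficient condition, valid for arbitrary surface tensions and junctions.

## 1. Results

### Setting

Fix $d\ge2$ and tensions $\sigma_{ij}=\sigma_{ji}>0$ for $i\ne j$ in $\{1,\dots,P\}$, with $\sigma_{ii}=0$. We call $\sigma$ *simplicial* if $\sigma_{ij}=|p_i-p_j|$ for affinely independent points $p_i$. Equal tensions are simplicial.

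A *partition* is a map $u:M\to\{1,\dots,P\}$ whose phases $\Omega_i=\{u=i\}$ have locally finite perimeter. Let $\chi_i=1_{\Omega_i}$, and let $S_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$, with unit normal $\nu_{ij}$ pointing from $i$ to $j$. Put
$$E(u)=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}(S_{ij}),\qquad \|u-u'\|=|\{u\ne u'\}|.$$
For the reference partition $\bar u$ we write $\bar\chi_i$ and $n_{ij}$. Let $F_i$ be the support of $\bar\chi_i$, and let $K(x)=\{i:x\in F_i\}$. We consider two cases.

* **Dirichlet case.** $M\subset\mathbb R^d$ is open and $D\subset M$ is compact. Competitors equal $\bar u$ off $D$, and energies are computed in a relatively compact neighbourhood of $D$.
* **Closed case.** $M=D$ is a flat torus, or $M=D=\mathbb R^d$ and $\bar u$ is nonconstant but constant outside a ball. Competitors have finite $E(u)$ and $\|u-\bar u\|$.

A tuple $q\in(\mathbb R^d)^P$ is *admissible at $x$* if $|q_j-q_i|\le\sigma_{ij}$ for all $i\neq j$, with strict inequality when $i\notin K(x)$.

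### Previous results

The main theorem of [FHLS] gives L¹-local minimality in the Dirichlet case for $d=2$, simplicial $\sigma$, straight interfaces and balanced triple junctions. It builds on the paired calibrations of Lawlor and Morgan [LM1]. See also [PP].

For one smooth interface, strict stability implies local minimality by work of White [W], Morgan–Ros [MR] and Acerbi–Fusco–Morini [AFM]. With junctions, quadratic stability is known for particular minimizers, such as the planar double bubble [CLM], the planar lens [BCT] and, very recently, double bubbles in all dimensions [Z]. Hensel and Laux [HL] prove the quantitative isoperimetric inequality by calibration.

Small pieces of three minimal surfaces meeting at $120^\circ$ minimize area [LM2]. Morgan conjectured that stationary regular partitions with strictly minimizing tangent cones minimize area locally under volume constraints; see [MX, §1.1]. Leonardi and Maggi [LeM, §1] left the relation between strict stability and local minimality of clusters in $\mathbb R^3$ for future work. We know of no earlier general criterion that covers curved tetrahedral singularities.

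### Curved partitions

Fix $\alpha\in(0,1)$. We call $\bar u$ a *Plateau partition* if each $x_0$ has a neighbourhood $U$, called a *chart*, with the following properties. It meets only the phases in $K=K(x_0)$. There are functions $f_i\in C^{1,\alpha}(U)$, $i\in K$, with affinely independent gradients, such that
$$F_i\cap U=\{f_i=\max_{j\in K} f_j\}.$$
For $d=3$ this is the local structure of soap bubble clusters found by Taylor [T]. Put
$$\Gamma_{ij}=F_i\cap F_j,\qquad \Sigma_{ij}=\{x:K(x)=\{i,j\}\},\qquad J=\{|K(x)|=3\},\qquad Z=\{|K(x)|\ge4\}.$$
The partition is *critical* with pressures $\lambda_i\in\mathbb R$ if
$$\sigma_{ij}\operatorname{div}_{\Sigma_{ij}}n_{ij}=\lambda_i-\lambda_j\ \text{ on }\Sigma_{ij},\qquad \sigma_{ij}n_{ij}+\sigma_{jk}n_{jk}+\sigma_{ki}n_{ki}=0\ \text{ on }J .$$
The second equation is Herring's condition. To exclude nucleation of absent phases we assume:

**(N)** At every $x$ there is an admissible tuple with $q_j-q_i=\sigma_{ij}n_{ij}(x)$ for all distinct $i,j\in K(x)$.

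Condition (N) is automatic for simplicial $\sigma$, by an argument from [FHLS]. By continuity, Herring's condition holds for all triples in $K(x)$, which gives the vectors $q_i$ for $i\in K(x)$. The map $p_i\mapsto q_i$ extends to an isometry on the affine hull of these $p_i$. Compose it with the orthogonal projection onto that hull. Every edge of the simplex with an endpoint outside the hull is strictly shortened.

Define the deficit
$$\Delta(u)=E(u)-E(\bar u)-\sum_i\lambda_i\int(\chi_i-\bar\chi_i).$$
Let $\mathscr H$ be the space of compactly supported families $h_{ij}=-h_{ji}\in H^1(\Sigma_{ij})$ whose traces satisfy
$$\sigma_{ij}h_{ij}+\sigma_{jk}h_{jk}+\sigma_{ki}h_{ki}=0\quad\text{on }J.\tag{1}$$
Let $\mathscr H_D$ consist of those that vanish off $D$.

If $u_t$ is the image of $\bar u$ under the flow of $X\in C_c^\infty(M\setminus Z;\mathbb R^d)$, set $Q(X\cdot n)=\frac{d^2}{dt^2}\Delta(u_t)|_{t=0}$. This is the usual second variation. Lemma 9 shows that it is well defined and has a unique continuous extension to $\mathscr H$.

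Let $G$ be the isometry group of $M$ in the closed case, and the trivial group in the Dirichlet case. We call $h$ *trivial* if $h=X\cdot n$ for an infinitesimal generator $X$ of $G$.

**Theorem 1.** *Let $\bar u$ be a critical Plateau partition satisfying (N), and let $I\subset\{1,\dots,P\}$, possibly empty. Suppose that $Q(h)>0$ for every nontrivial $h\in\mathscr H_D$ with $\sum_{j\neq i}\int h_{ij}=0$ for all $i\in I$. Then there are $c,\delta>0$ such that*
$$\Delta(u)\ \ge\ c\,\inf_{\iota\in G}\|u\circ\iota-\bar u\|^2$$
*for every competitor with $\|u-\bar u\|\le\delta$ and $\int(\chi_i-\bar\chi_i)=0$ for all $i\in I$.*

When the unconstrained phases have zero pressure, $\Delta(u)=E(u)-E(\bar u)$. Thus every strictly stable bubble cluster or periodic foam in $\mathbb R^3$ obeying Plateau's laws is a strict L¹-local minimizer modulo isometries.

**Corollary 2.** *Let $\bar u$ be any critical Plateau partition satisfying (N). Every point is the centre of a ball such that $\Delta(u)>0$ for all partitions $u\ne\bar u$ that agree with $\bar u$ outside that ball.*

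This is a converse to Taylor's theorem for partitions, including tetrahedral points. It proves Morgan's conjecture, read as a statement about small balls, for Plateau partitions in all dimensions.

### Flat partitions

Flat partitions can be degenerate, as the hexagonal networks in [FHLS] show. For them no hypothesis on $Q$ is needed, and more general junctions are allowed.

**Theorem 3.** *Consider the Dirichlet case or a torus, with any $d\ge 2$ and any $\sigma$. Suppose that each $x$ has an admissible tuple $q^x$ such that $q^x_j-q^x_i=\sigma_{ij}n_{ij}$ almost everywhere on the $(i,j)$-interface of $\bar u$ near $x$, for all $i\neq j$. Then $E(u)\ge E(\bar u)$ for all competitors with $\|u-\bar u\|$ small enough.*

For simplicial $\sigma$ this covers every flat critical Plateau partition. The case $d=2$ gives the theorem of [FHLS], after prolonging the segments across the boundary.

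**Theorem 4.** *Let $d=2$ and let $\sigma$ be arbitrary. Let $\bar u$ partition a bounded smooth domain by a finite graph of straight edges, which reach the boundary transversally and at distinct endpoints. Then $\bar u$ is an L¹-local minimizer for its boundary trace if and only if its tangent cone at every interior point minimizes $E$ under compactly supported perturbations.*

We use standard facts on BV functions from [AFP]. No regularity theory for competitors is used.

## 2. Relative energy and proof of Theorem 3

Let $\xi_i$ be continuous $W^{1,1}$ vector fields near $D$, compactly supported if $D=\mathbb R^d$. Assume that
$$|\xi_j-\xi_i|\le\sigma_{ij},\qquad \xi_j-\xi_i=\sigma_{ij}n_{ij}\ \text{ on the }(i,j)\text{-interface of }\bar u.\tag{2}$$
As in [FHLS], let $R$ be the measure with density $e=\sigma_{ij}-(\xi_j-\xi_i)\cdot\nu_{ij}\ge0$ on $S_{ij}$, and let $R(u)$ be its total mass. The measure $\sum_i\xi_i\cdot D\chi_i$ has density $(\xi_j-\xi_i)\cdot\nu_{ij}$ on $S_{ij}$. Integration by parts therefore gives
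$$\Delta(u)=R(u)+\int g_u\,dx,\qquad g_i:=\operatorname{div}(\xi_j-\xi_i)+\lambda_j-\lambda_i\ \text{ on }F_j.\tag{3}$$
Here $g_u(x)=g_{u(x)}(x)$, and we use the same notation for other indexed families.

**Proof of Theorem 3.** Take $\lambda=0$. Choose a ball $B_x$ about each $x$ that meets only the phases in $K(x)$ and on which $q^x$ has the stated property. If $y\in B_x$, then
$$q^x_j-q^x_i=q^y_j-q^y_i\qquad\text{for } i,j\in K(y).\tag{4}$$
Indeed, this holds for phases sharing an interface of positive area in a small ball about $y$, and that adjacency graph on $K(y)$ is connected.

Let $\xi=\sum_a\zeta_aq^{x_a}$, where $(\zeta_a)$ is a finite smooth partition of unity near $D$ subordinate to such balls. Then (2) holds and the $g_i$ are bounded. By (4), $g_i=0$ near $y$ whenever $i\in K(y)$.

Fix $y\in D$ and an index $a$ with $\zeta_a(y)>0$. Choose $s$ so that $B(y,2s)\subset B_y$, and so that on this ball $\zeta_a$ is bounded below and $g_i=0$ for $i\in K(y)$. After adding a common vector to $q^y$, we have $q_i^y=q_i^{x_a}$ for $i\in K(y)$.

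Let $R^y$ and $R^a$ be the relative energy measures of these two constant tuples, and let $A=\bigcup_{i\notin K(y)}\Omega_i$. On $B(y,2s)$, admissibility gives
$$c\,|D1_A|\le R^y=R^a+\sum_{i\notin K(y)}(q_i^{x_a}-q_i^y)\cdot D\chi_i,\qquad R^a\le CR .$$
Put $m(t)=|A\cap B(y,t)|$. For $i\notin K(y)$ and almost every $t$, the vector $D\chi_i(B(y,t))$ has length at most $m'(t)$. So the isoperimetric inequality yields
$$m(t)^{1-1/d}\le C_0\,(R(u)+m'(t))\qquad\text{for a.e. } t<2s.$$

We conclude as in infiltration lemmas [Le]. If $m(s)^{1-1/d}>2C_0R(u)$, then $(m^{1/d})'\ge1/(2dC_0)$ on $(s,2s)$. This is impossible when $\|u-\bar u\|$ is small, because $m(2s)\le\|u-\bar u\|$. Hence $m(s)\le2C_0\|u-\bar u\|^{1/d}R(u)$.

Covering $D$ by finitely many balls $B(y,s)$ gives $\int|g_u|\le C\|u-\bar u\|^{1/d}R(u)$. By (3), $E(u)-E(\bar u)\ge R(u)/2$ for small $\|u-\bar u\|$. ∎

## 3. Proof of Theorem 4

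A better competitor for a tangent cone can be scaled into an arbitrarily small ball. This proves necessity.

For sufficiency, define the *cost* of a partition of an interval as the sum of $\sigma$ over its jumps. If $\bar u$ has an $(i,j)$-edge, then every such partition running from $i$ to $j$ costs at least $\sigma_{ij}$. Otherwise, inserting long thin parallel layers would improve the flat tangent cone.

Suppose that $u_n\to\bar u$, with the same trace and with $E(u_n)<E(\bar u)$. Prolong the edges slightly across the boundary, call the resulting graph $\Gamma$, and extend $u_n$ by the extended $\bar u$. Slicing thin rectangles perpendicularly to the edges gives $\liminf E(u_n;U)\ge E(\bar u;U)$ for every open $U$. Together with the bound on the total energy, this shows that the energy measures converge weakly.

Fix a small $t_0$. The energy of $u_n$ in the collar $\{t_0/2\le\operatorname{dist}(\cdot,\Gamma)\le2t_0\}$ tends to zero. By slicing, for large $n$ there is $t\in(t_0,2t_0)$ such that the traces of $u_n$ on $\{\operatorname{dist}(\cdot,\Gamma)=t\}$ equal $\bar u$.

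Consider the perpendicular slices of length $4t_0$ through the middle third of an $(i,j)$-edge. Their mean cost is at most $\sigma_{ij}+o(1)$. Outside a set of measure $o(1)$ they agree with $\bar u$ in the collar, and so cost at least $\sigma_{ij}$. The set of possible costs is discrete. Hence, for large $n$, some slice agrees with $\bar u$ in the collar, costs exactly $\sigma_{ij}$, and is the trace of $u_n$ from both sides.

Cut $\{\operatorname{dist}(\cdot,\Gamma)<t\}$ along one such slice per edge. Cut off the prolonged ends by slices outside the domain. Each piece $Y$ is a truncated neighbourhood of a tangent cone, possibly a line.

We build a competitor for this cone. Use $u_n$ on $Y$. Beyond each cut, join all jump points of the slice by straight segments to the point of the ray at distance $L$, and fill the resulting triangles with the phases of the slice. Use the cone elsewhere. Each tapered arm has energy $\sigma_{ij}L+O(1/L)$.

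Minimality of the cone gives $E(u_n;Y)\ge E(\bar u;Y)$ as $L\to\infty$. Summing over the pieces gives $E(u_n)\ge E(\bar u)$, a contradiction. ∎

## 4. Calibrations for curved partitions

From now on $\bar u$ is a critical Plateau partition satisfying (N). Constants in $\lesssim$ and $\approx$ do not depend on the competitor. In the Dirichlet case we work in a small neighbourhood of $D$. Set
$$\rho_i=\min\{1,\operatorname{dist}(\cdot,F_i)\},\quad r=\min\{1,\operatorname{dist}(\cdot,Z)\},\quad r_i=r+\rho_i,\quad F_T=\bigcap_{i\in T}F_i .$$

In a small chart fix $i\in K$. The functions $z_j=f_j-f_i$ for $j\in K\setminus\{i\}$, completed by linear functions, form $C^{1,\alpha}$ coordinates. We call them *$i$-coordinates*. In these coordinates the sets $F_T$, $T\subset K$, are convex polyhedral cones. One reaches $F_T$ by raising the $f_j$, $j\in T$, to $\max f$. Hence
$$\rho_i\approx\max f-f_i\ \ (i\in K),\qquad \min\{1,\operatorname{dist}(\cdot,F_T)\}\approx\sum_{i\in T}\rho_i .\tag{5}$$
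In particular, if $P\geq4$, then $r$ is comparable to the fourth smallest of the $\rho_i$.

The next lemma is a scale-invariant form of the regularity theorem of [KNS]. A similar scaling argument appears in [MN].

**Lemma 5.** *There is $c>0$ with the following property. For $y\notin Z$ let $\ell=\ell(y)=\min\{1,\min_{i\notin K(y)}\rho_i(y)\}$. On $B(y,c\ell)$ there is a smooth diffeomorphism $\Phi_y$ onto its image that fixes $y$, carries $\bar u$ to its tangent cone at $y$, and satisfies*
$$|D^k(\Phi_y-\mathrm{id})|\lesssim\ell^{1+\alpha-k}\qquad(0\le k\le3).$$

**Proof.** For $|K(y)|=1$ take the identity. For $|K(y)|=2$ use interior estimates for graphs of constant mean curvature.

Let $|K(y)|=3$. Move $y$ to $0$, dilate by $1/(c_0\ell)$ with $c_0$ small, and put $\delta=(c_0\ell)^\alpha$. The tangent cone consists of three half-hyperplanes $\{x''+t\mu_m:x''\in\mathbb R^{d-2},\,t\ge0\}$. Their tensions $\sigma_m$ and cyclically oriented normals $n_m$ satisfy $\sum\sigma_mn_m=\sum\sigma_m\mu_m=0$. The $m$-th sheet has constant mean curvature $O(\delta)$. It lies in a graph $x''+t\mu_m+\gamma_m(x'',t)n_m$ with $\|\gamma_m\|_{C^{1,\alpha}}\lesssim\delta$.

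Fix a linear map $\Lambda:\mathbb R^3\to\operatorname{span}\{n_m\}$ with $\Lambda w\cdot n_m=w_m$ whenever $\sum\sigma_mw_m=0$. By the implicit function theorem, the system
$$w_m=\gamma_m(x'',t+\Lambda w\cdot\mu_m),\qquad m=1,2,3,$$
has a unique small solution $w(x'',t)$, and $\|w\|_{C^{1,\alpha}}\lesssim\delta$. If $x''+p$ is the junction point over $x''$, then $(p\cdot n_m)_m$ solves the system at $t=0$. So $\sum\sigma_mw_m=0$ on $\{t=0\}$, and the maps
$$X_m=x''+(t+\Lambda w\cdot\mu_m)\mu_m+w_mn_m,\qquad t\ge0,$$
parametrize the sheets and agree on $\{t=0\}$.

The area element of $X_m$ is $1+\Lambda\partial_tw\cdot\mu_m+\frac12|\nabla w_m|^2+O(|Dw|^3)$. The weighted sum of the area elements is therefore a smooth function
$$\mathcal A(Dw)=\text{const}+\tfrac12\sum\sigma_m|\nabla w_m|^2+O(|Dw|^3).$$
A variation $\phi$ of $w$ with $\sum\sigma_m\phi_m=0$ on $\{t=0\}$ moves the three boundaries by the same vector. Herring's condition then cancels the boundary terms in the first variation, so
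$$\int D\mathcal A(Dw)\cdot D\phi=\int\mathcal B(Dw)\cdot\phi .$$
Here the mean curvature term $\mathcal B$ is smooth, and it is $O(\delta)$ together with its derivatives.

The principal part at $Dw=0$ is the Laplacian. It carries a Dirichlet condition for $\sum\sigma_mw_m$ and Neumann conditions for the two $\sigma$-orthogonal components. Tangential difference quotients of $w$ solve a linear system whose coefficients are $O(\delta)$-close to these in $C^\alpha$. Its right side is a tangential derivative of a function of size $O(\delta)$ in $C^\alpha$. Schauder estimates bound the tangential derivatives of $w$ by $C\delta$ in $C^{1,\alpha}$, and the equation then bounds $\partial_t^2w$. Iterating, $w$ is smooth, with $\|w\|_{C^4}\lesssim\delta$ on a smaller half-ball.

Extend the sheets smoothly across the junction. They have defining functions $\phi_m=\sigma_mn_m\cdot x+O(\delta)$ in $C^4$. Since $\phi_3$ vanishes on $\{\phi_1=\phi_2=0\}$, we can write $\phi_3=-a\phi_1-b\phi_2$ with $a,b=1+O(\delta)$ in $C^3$. Define $\Phi$ by keeping $x''$ and requiring $\sigma_1n_1\cdot\Phi=a\phi_1$ and $\sigma_2n_2\cdot\Phi=b\phi_2$. Then $\sigma_3n_3\cdot\Phi=\phi_3$, so $\Phi$ flattens all three sheets. Scaling back proves the lemma. ∎

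Our calibrations are averages of rotated copies of one fixed tuple. Rotated frames were used at triple junctions in [FHLS2].

**Lemma 6.** *Let $q$ be the tuple given by (N) at $x_0$. There are a chart $U$ about $x_0$, defining functions $f_i$, and fields $\xi^U_i\in C^\alpha(U)$ with the following properties.*

1. *The $f_i$ are smooth off $Z$, and $|D^2f_i|\lesssim r^{\alpha-1}$.*
2. *The $\xi_i^U$ are $C^2$ on each $F_j\setminus Z$, with $|D^k\xi_i^U|\lesssim r^{\alpha-k}$ there for $k=1,2$.*
3. *Off $Z$ we have $\xi_i^U=\sum_a\omega_aO_aq_i$, where $(\omega_a)$ is a smooth, locally finite partition of unity. Each $O_a$ is a continuous $SO(d)$-valued field near $\operatorname{supp}\omega_a$, is $C^2$ on each $F_j$, and satisfies*
$$O_a(q_j-q_i)=\sigma_{ij}n_{ij}\quad\text{on }\Gamma_{ij}.\tag{6}$$

**Proof.** *Step 1: a Hölder field of rotations.* The $q_i$, $i\in K$, are affinely independent. For $T\subset K$ let $L_T=\operatorname{span}\{q_j-q_i:i,j\in T\}$. For $x\in F_T$, the assignment $q_j-q_i\mapsto\sigma_{ij}n_{ij}(x)$ defines a linear map on $L_T$, by Herring's condition. This map is an isometry because it preserves all edge lengths.

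To *correct* a matrix at $x\in F_T$, first replace its restriction to $L_T$ by this isometry. Then apply Gram–Schmidt to the images of a fixed orthonormal basis that begins with a basis of $L_T$. This operation fixes every rotation that already has the prescribed restriction, and it is smooth near such rotations.

Start with the corrected identity on $F_K$ and proceed by decreasing $|T|$, down to $|T|=1$. At each stage extend the field from $\bigcup_{T'\supsetneq T}F_{T'}$ to $F_T$ in $C^\alpha$, and correct it. By (5), a continuous function on such a union is $C^\alpha$ if it is $C^\alpha$ on each piece. After shrinking $U$, we obtain $O\in C^\alpha(U;SO(d))$ satisfying (6).

*Step 2: piecewise smooth fields.* For $y\notin Z$, repeat this construction on $B(y,c\ell(y))$ in the coordinates $\Phi_y$, starting from the constant matrix $O(y)$. This time use the following extensions.

* From a triple junction to a sheet, extend constantly along rays.
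* From two sheets to the wedge between them, use $\phi(s,t)=\phi(s,0)+\phi(0,t)-\phi(0,0)$, in linear coordinates in which the wedge is $\{s,t\ge0\}$.
* If $|K(y)|=2$, extend constantly along normals.

These extensions preserve constants and $C^2$ bounds. After decreasing $c$, Lemma 5 gives a continuous field of rotations $O_y$ that satisfies (6) and, on each $F_j$,
$$|D^k(O_y-O(y))|\lesssim\ell^{\alpha-k}\qquad(k\le2).$$

Let $f_i^y$ be the first-order Taylor polynomial of $f_i$ at $y$, composed with $\Phi_y$. Then $f_i^y=f_j^y$ on $\Gamma_{ij}$. Moreover $|D^k(f^y-f)|\lesssim\ell^{1+\alpha-k}$ for $k\le1$, and $|D^2f^y|\lesssim\ell^{\alpha-1}$. If $x_0\notin Z$, taking $y=x_0$ proves the lemma.

*Step 3: gluing near $x_0\in Z$.* We claim that every nearby $x\notin Z$ lies in a ball $B(y,c\ell(y)/2)$ with $\ell(y)\approx r(x)$. Let $0=d_1\le\dots\le d_4$ be the four smallest numbers $\rho_i(x)$, and fix a small $\theta>0$. Take the largest $m\le3$ with $d_m\le\theta d_{m+1}$. Then $d_{m+1}\ge\theta^2d_4$. By (5), the $m$ nearest phases have a common point $y$ with $|x-y|\lesssim\theta d_{m+1}$. For small $\theta$ we get $\ell(y)\approx d_{m+1}$, and the claim follows.

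So there is a Whitney partition of unity $(\omega_a)$ off $Z$, with bounded overlap and $|D^k\omega_a|\lesssim r^{-k}$, subordinate to balls $B(y_a,c\ell(y_a))$ with $\ell(y_a)\approx r$. Put
$$\xi_i^U=\sum_a\omega_aO_{y_a}q_i,\qquad\tilde f_i=\sum_a\omega_af_i^{y_a},$$
and use $Oq_i$ and $f_i$ on $Z$. Since $\sum_a D^k\omega_a=0$ for $k\ge1$, Step 2 gives the derivative bounds in 1 and 2. It also gives
$$|\xi_i^U-Oq_i|+|D\tilde f-Df|+r^{-1}|\tilde f-f|\lesssim r^\alpha .$$
Hence $\xi^U\in C^\alpha$ and $\tilde f\in C^{1,\alpha}$.

Finally, $\tilde f_i=\tilde f_j$ on $\Gamma_{ij}$. From a point of $F_i$ we reach $\Gamma_{ij}$ by raising $z_j$ to $0$, and near $x_0$ the function $\tilde f_j-\tilde f_i$ increases strictly along this path. So $\tilde f_j\le\tilde f_i$ on $F_i$, with equality exactly on $\Gamma_{ij}$. Thus the $\tilde f_i$ are again defining functions. ∎

Write $v^U_{ij}=(\xi_j^U-\xi_i^U)/\sigma_{ij}$. For fixed $i\in K$ the normals $n_{ij}(x_0)$ are linearly independent. After shrinking $U$, there are therefore constant vectors $b_i$ with
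$$b_i\cdot v_{ij}^U\ge2\quad\text{on }U,\qquad j\in K\setminus\{i\}.\tag{7}$$

Cover $D$ by finitely many such charts. If $D=\mathbb R^d$, one of them is the exterior of a large ball, with $\xi^U=0$. Take a subordinate smooth partition of unity $(\zeta_U)$ and set $\xi=\sum_U\zeta_U\xi^U$. These fields are continuous, lie in $W^{1,1}$, and satisfy (2). So (3) holds.

Off $Z$, the field $\xi_j-\xi_i$ is a convex combination of fields that, near $\Gamma_{ij}$, have constant length $\sigma_{ij}$ and equal $\sigma_{ij}n_{ij}$ on $\Gamma_{ij}$. Its one-sided normal derivatives on $\Sigma_{ij}$ are therefore tangential. Hence its divergence there is $\lambda_i-\lambda_j$ from either side.

So $g_i|_{F_j}$ vanishes on $\Gamma_{ij}\setminus Z$. Also $|g_i|\lesssim r^{\alpha-1}$ and $|Dg_i|\lesssim r^{\alpha-2}$ on $F_j$. Where $\rho_i\ll r$, we integrate along a path in $F_j$ of length $\lesssim\rho_i$ that ends on $\Gamma_{ij}$. This gives
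$$|g_i|\lesssim r^{\alpha-2}\min\{\rho_i,r\}.\tag{8}$$

## 5. Coercivity

For $0<\kappa\le2$ define
$$V_\kappa=\sum_i\int_{\Omega_i}\rho_i\,r_i^{\kappa-2}\,dx,\qquad A_\kappa=\sum_i\int\rho_i^2\,r_i^{\kappa-2}\,d|D\chi_i|,\qquad W(u)=V_2=\int\rho_u\,dx .$$
These quantities are finite, and up to constants they decrease in $\kappa$. Since $|\{0<\rho_i<t\}|\lesssim t$, we have $\|u-\bar u\|\lesssim t+W/t$ for $0<t\le 1$. Hence
$$\|u-\bar u\|^2\lesssim W(u)\quad\text{if }W(u)\le1.\tag{9}$$

For each chart choose a smooth cutoff $\eta$ supported in $\{\zeta_U>0\}$, so that the interiors of the sets $\{\eta=1\}$ cover $D$. The density $e$ is the $\zeta_U$-average of the nonnegative densities of the charts. For a unit vector $\nu$ we have
$$1-v\cdot\nu=\tfrac12|\nu-v|^2+\tfrac12(1-|v|^2).\tag{10}$$
Thus, on $S_{ij}\cap\operatorname{supp}\eta$,
$$e\gtrsim|\nu_{ij}-v^U_{ij}|^2\ \text{ if }i,j\in K,\qquad e\gtrsim1\ \text{ otherwise}.\tag{11}$$

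**Lemma 7.** *For bounded continuous $\phi\ge0$ in $W^{1,1}_{\rm loc}$,*
$$\int\eta\phi\,d|D\chi_i|\lesssim\int\phi\,dR+\int_{\Omega_i\cap U}(\phi+|\nabla\phi|).$$
*In particular $A_\kappa\lesssim R(u)+V_\kappa$.*

**Proof.** If $i\notin K$, use (11). If $i\in K$, then (7) and (11) give $1\le b_i\cdot\nu_{ij}+Ce$ on each $S_{ij}\cap\operatorname{supp}\eta$. Multiply by $\eta\phi$ and apply the divergence theorem on $\Omega_i$. For the last claim take $\phi=\rho_i^2r_i^{\kappa-2}$ and sum over the charts. ∎

In a chart, define the *tilt* on $S_{ij}\cap\operatorname{supp}\eta$ by
$$\tau=\Big|\nu_{ij}-\frac{\nabla(f_j-f_i)}{|\nabla(f_j-f_i)|}\Big|\ \text{ if }i,j\in K,\qquad\tau=1\ \text{ otherwise}.$$
We write $\int\tau^2$ for the integral over all these interfaces.

The unit field in this definition agrees with $v_{ij}^U$ on $\Gamma_{ij}$. Both fields are $C^\alpha$ with gradients $O(r^{\alpha-1})$. So they differ by $O(t(r+t)^{\alpha-1})$, where $t=\rho_i+\rho_j$. With (11), this gives
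$$\int\tau^2\lesssim R(u)+A_{2\alpha}\lesssim R(u)+V_\alpha.\tag{12}$$

In $i$-coordinates, the outer normal of $\Omega_i$ lies within $C\tau$ of a positive coordinate direction. Hence for *every* coordinate $z_a$ we have the one-sided bound
$$(\partial_a\chi_i)^+\lesssim\tau\,|D\chi_i|\quad\text{on }\operatorname{supp}\eta.\tag{13}$$
This bound is the source of the following estimates, which rule out concentration at the singular set.

**Proposition 8.** *Let $\beta=\alpha/2$ and $\gamma=1/(d-1)$. If $R(u)+W(u)\le\varepsilon^2\le1$, then*
$$V_\beta+A_\beta+\int\tau^2\lesssim\varepsilon^2,\tag{14}$$
$$\int_{\{r<s\}}|g_u|\lesssim s^\beta\varepsilon^2\qquad(0<s\le1),\tag{15}$$
$$\int\rho_u^{1+\gamma}\lesssim\varepsilon^{2+\gamma}.\tag{16}$$

**Proof of (14).** Fix a chart and a phase $i$. If $i\notin K$ or $|K|\le3$, then $r_i\approx1$ on $\operatorname{supp}\eta$, and the contribution to $V_\beta$ is $O(W)$.

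Otherwise use $i$-coordinates and fix distinct $l,a,b\in K\setminus\{i\}$. Put
$$s_a=z_l-z_a,\qquad s_b=z_l-z_b,\qquad t=z_l+s_a+s_b .$$
On the wedge $\mathcal W=\{z_l,s_a,s_b>0\}$ consider the vector field
$$Y=z_l\,t^{\beta-2}(s_a\partial_a+s_b\partial_b).$$
Its components are nonnegative, and
$$-\operatorname{div}Y=z_lt^{\beta-2}\Big(2-(2-\beta)\frac{s_a+s_b}{t}\Big)\ge\beta z_lt^{\beta-2}.$$

We also have $|Y|\le z_lt^{\beta-1}\lesssim\rho_ir_i^{\beta-1}$. To see this, note that (5) gives $z_l\lesssim\rho_i$ and $r_i\lesssim\rho_i+t$. If $t\ge\rho_i$, then $t\gtrsim r_i$. If $t<\rho_i$, then $r_i\approx\rho_i$ and $z_lt^{\beta-1}\le\rho_i^\beta$.

Let $\theta\in C_c^\infty((0,\infty);[0,1])$. The function $\theta(s_a/s_b)$ is constant along $Y$. The field $\theta(s_a/s_b)Y$, extended by zero, is continuous and in $W^{1,1}$. Integrate $\chi_i\operatorname{div}(\eta\theta Y)$ by parts, use (13), and let $\theta\uparrow1$. We get
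$$\int_{\Omega_i\cap\mathcal W}\eta\,z_lt^{\beta-2}\lesssim\int\eta\,\rho_ir_i^{\beta-1}\tau\,d|D\chi_i|+V_{1+\beta}\lesssim A_\alpha+\int\tau^2+V_\alpha .$$
By Lemma 7 and (12), the right side is $\lesssim R(u)+V_\alpha$.

At a point of $F_l$ we have $\rho_i\approx z_l$, $\rho_a\approx s_a$ and $\rho_b\approx s_b$. Among the four nearest phases in $K$ there are two, $a$ and $b$, different from $i$ and $l$. For this choice $t\lesssim r_i$, and so $\rho_ir_i^{\beta-2}\lesssim z_lt^{\beta-2}$. Summing over all indices and charts gives
$$V_\beta\lesssim R(u)+V_\alpha .$$
Since $\beta<\alpha$, we have $V_\alpha\le\vartheta V_\beta+C_\vartheta W$ for every $\vartheta>0$. As $V_\beta$ is finite, we can absorb it and obtain $V_\beta\lesssim\varepsilon^2$. Lemma 7 and (12) give the rest of (14).

**Proof of (15).** For $z'\in\mathbb R^3$ we have $\operatorname{div}(z'/|z'|)=2/|z'|$. Hence $\int w/|z'|\le\frac12|Dw|(\mathbb R^d)$ for compactly supported $w\ge0$ in $BV(\mathbb R^3\times\mathbb R^{d-3})$.

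In chart coordinates, $Z$ lies in finitely many subspaces of codimension three. Taking $w=\eta\chi_i\rho_i^2r_i^{\beta-2}$ gives
$$\int_{\Omega_i}\rho_i^2r_i^{\beta-2}r^{-1}\lesssim A_\beta+V_\beta\lesssim\varepsilon^2 .$$
Distinguishing the cases $\rho_i\le r$ and $\rho_i>r$ in (8), we find
$$|g_i|\lesssim r^\beta\big(\rho_ir_i^{\beta-2}+\rho_i^2r_i^{\beta-2}r^{-1}\big).$$
This proves (15).

**Proof of (16).** We use Gagliardo's inequality for nonnegative $w\in BV(\mathbb R^d)$:
$$\int w^{1+\gamma}\le\prod_{a=1}^d|\partial_aw|(\mathbb R^d)^\gamma .$$
If $i\notin K$, take $w=\eta\chi_i$. Since $\rho_i\approx1$ on $\operatorname{supp}\eta$, (14) shows that all its derivatives have mass $O(\varepsilon^2)$.

If $i\in K$, take $w=\eta\chi_i(z_l)^+$ in $i$-coordinates, for $l\in K\setminus\{i\}$. The measure $\partial_aw$ has integral zero, so its mass is twice that of its positive part. For $a\ne l$, (13) and (14) bound this by
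$$C\int\eta\rho_i\tau\,d|D\chi_i|+CW\lesssim\varepsilon^2.$$
For $a=l$ there is the additional term $C\|u-\bar u\|$, which is $O(\varepsilon)$ by (9). Hence $\int w^{1+\gamma}\lesssim\varepsilon^{2+\gamma}$. Since $\rho_i\approx\max_l(z_l)^+$, this proves (16). ∎

## 6. The second-order limit

Let $y\in\Sigma_{ij}$, $n=n_{ij}(y)$ and $v=(\xi_j-\xi_i)/\sigma_{ij}$. As $t\to0^\pm$, locally uniformly in $y$,
$$v(y+tn)=n+a^\pm t+O(t^2),\qquad1-|v(y+tn)|^2=b^\pm t^2+o(t^2).$$
Likewise $g_i(y+tn)=c^+t+o(t)$ for $t>0$, and $g_j(y+tn)=c^-|t|+o(t)$ for $t<0$. The coefficients are continuous on $\Sigma_{ij}$, and they satisfy $b^\pm\ge0$ and $|a^\pm|^2+b^\pm+|c^\pm|\lesssim r^{\alpha-2}$. Define
$$\mathcal R(h)=\frac12\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\big(|\nabla h_{ij}+a^\pm h_{ij}|^2+b^\pm h_{ij}^2\big),\qquad\mathcal G(h)=\frac12\sum_{i<j}\int_{\Sigma_{ij}}c^\pm h_{ij}^2,$$
where $\pm$ is the sign of $h_{ij}$.

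**Lemma 9.** *The families $X\cdot n$ with $X\in C_c^\infty(M\setminus Z;\mathbb R^d)$ are $H^1$-dense in $\mathscr H$. The functionals $\mathcal R$ and $\mathcal G$ are $H^1$-continuous, and $Q=2(\mathcal R+\mathcal G)$.*

**Proof.** In a chart, $\Gamma_{ij}$ is a convex polyhedral cone, and $Z\cap\Gamma_{ij}$ has codimension two in it. By (5), $r\approx\min\{1,\operatorname{dist}(\cdot,Z\cap\Gamma_{ij})\}$ on $\Gamma_{ij}$. The planar Hardy–Leray inequality states that
$$\int\frac{\phi^2}{|z|^2\log^2|z|}\le4\int|\nabla\phi|^2\qquad\text{for }\phi\in H^1_0(B_1).$$
Together with Sobolev extension and Fubini's theorem, it gives
$$\int\frac{h^2}{r^2\log^2(2/r)}\lesssim\|h\|_{H^1}^2.\tag{17}$$
This proves continuity.

For density, multiply $h$ by a cutoff that is $0$ for $r<s^2$, is $1$ for $r>s$, and is affine in $\log r$ in between. By (17), the product converges to $h$ in $H^1$ as $s\to0$. So we may assume that $h$ vanishes near $Z$. Away from $Z$ the sheets are smooth manifolds with boundary.

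Families with zero traces are limits of smooth families compactly supported in the $\Sigma_{ij}$, and these have the form $X\cdot n$. By (1), the traces of a general $h$ are the normal components of one $H^{1/2}$ vector field on $J$. Approximate that field by restrictions of smooth fields $X$, and use a bounded right inverse of the trace. This proves density.

Finally let $u_t$ be the image of $\bar u$ under the flow of such an $X$, and let $h=X\cdot n$. Near $\Gamma_{ij}\cap\operatorname{supp}X$, the field $v$ is a convex combination of Lipschitz unit fields that equal $n_{ij}$ on $\Gamma_{ij}$. Hence $e=O(t^2)$ uniformly on the interfaces of $u_t$. Also $g_{u_t}=O(t)$, and it is supported within distance $O(t)$ of the interfaces of $\bar u$.

The expansions above, (10) and dominated convergence now give $R(u_t)/t^2\to\mathcal R(h)$ and $\int g_{u_t}/t^2\to\mathcal G(h)$ as $t\downarrow0$. By (3), $Q(h)=2(\mathcal R+\mathcal G)(h)$. ∎

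**Proposition 10.** *Let $u_k$ be competitors with $R(u_k)+W(u_k)\le\varepsilon_k^2$, where $0<\varepsilon_k\to0$. Along a subsequence there is $h\in\mathscr H_D$ such that*
$$\liminf\varepsilon_k^{-2}R(u_k)\ge\mathcal R(h),\tag{18}$$
$$\varepsilon_k^{-2}W(u_k)\to\tfrac12\|h\|_{L^2}^2,\qquad\varepsilon_k^{-2}\int g_{u_k}\to\mathcal G(h),\tag{19}$$
$$\varepsilon_k^{-1}\|u_k-\bar u\|\to\|h\|_{L^1},\qquad\varepsilon_k^{-1}\int(\chi_i^k-\bar\chi_i)\to\sum_{j\ne i}\int h_{ij}.\tag{20}$$

**Proof.** We drop the index $k$ where possible.

*Step 1: the regular part.* Take a thin tube, with normal coordinates $y+tn(y)$, over a relatively compact open subset of $\Sigma_{ij}$. By (14), the phases other than $i$ and $j$ have volume and perimeter $O(\varepsilon^2)$ in the tube. On $S_{ij}$ we have $t^2\lesssim\rho_i^2+\rho_j^2$ and $|\nu_{ij}-n(y)|^2\lesssim e+t^2$. By Lemma 7 and (14), in the tube,
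$$\mathcal H^{d-1}(S_{ij})\lesssim1,\qquad\int_{S_{ij}}\big(t^2+|\nu_{ij}-n(y)|^2\big)\lesssim\varepsilon^2.$$

Let $m_k$ be the image of the area measure of $S_{ij}$ under the map
$$y+tn(y)\mapsto(y,s,p)=\big(y,\ t/\varepsilon,\ (\nu_{ij}-n(y))/\varepsilon\big).$$
These measures have bounded mass and bounded second moments, so a subsequence converges weakly to a measure $m$.

Consider the rescaled sets $H_k=\{(y,s):u_k(y+\varepsilon sn(y))=i\}$. The $s$-derivative of $1_{H_k}$ is controlled by the area of $\partial^*\Omega_i$. Its $y$-derivatives are controlled by $\varepsilon^{-1}\int_{\partial^*\Omega_i}|\nu-n|\lesssim1$. By BV compactness, $H_k\to H$ locally in measure along a subsequence.

Apply the divergence theorem on $\Omega_i$ to the fields $\psi(y,t/\varepsilon)n(y)$ and $\varepsilon^{-1}\phi(y,t/\varepsilon)$, where $\psi$ is a test function and $\phi$ is a test field tangent to $\Sigma_{ij}$. In the limit,
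$$\int_H\partial_s\psi=\int\psi\,dm,\qquad\int_H\operatorname{div}_y\phi=\int\phi\cdot p\,dm .$$

The first identity shows that $H=\{s<h_{ij}(y)\}$ for some function $h_{ij}$. This function lies in $L^2$, by Fatou's lemma and $W\le\varepsilon^2$. The same identity shows that the $(y,s)$-marginal of $m$ is the image of area under $y\mapsto(y,h_{ij}(y))$.

In the second identity take $\phi(y)$ times a cutoff in $s$ that increases to $1$. It follows that $-\nabla h_{ij}(y)$ is the conditional mean of $p$ given $y$.

By (10), locally uniformly in $(y,s,p)$,
$$\varepsilon^{-2}e=\tfrac12\sigma_{ij}\big(|p-a^\pm s|^2+b^\pm s^2\big)+o(1),$$
where $\pm$ is the sign of $s$. Use $e\ge0$ and Jensen's inequality, exhaust each $\Sigma_{ij}$, and take a diagonal subsequence. This gives (18).

Fatou's lemma and (14) give $\int r^{\beta-2}h^2<\infty$. With (18), it follows that $h_{ij}\in H^1(\Sigma_{ij})$. Clearly $h=0$ off $D$.

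*Step 2: no concentration.* Up to a null set, $\{u\ne\bar u\}=\{\rho_u>0\}$. For large $L$ and small $s'$, split this set into three parts.

* The part $\{\rho_u>L\varepsilon\}$ has volume $O(\varepsilon/L)$. By (16), it contributes $O(L^{-\gamma}\varepsilon^2)$ to $W$.
* The part of $\{0<\rho_u\le L\varepsilon\}$ within distance $s'$ of $J\cup Z$ has volume $O(L\varepsilon(s'+L\varepsilon))$.
* The rest lies in the tubes of Step 1, at bounded rescaled height. There the convergence $H_k\to H$ applies.

Letting $k\to\infty$, then $s'\to0$, then $L\to\infty$ proves (20) and the first limit in (19). The same argument allows continuous weights in (20).

For the second limit in (19), apply this argument on $\{r\ge s\}$, where $|g_u|\lesssim s^{\alpha-2}\rho_u$. Then let $s\to0$, using (15).

*Step 3: the junction condition.* Work near a point of $J\cap D$, with phases $1,2,3$ say, in a chart where $\eta=1$ near that point. Write the $1$-coordinates as $(z',z'')$ with $z'=(z_2,z_3)$. Set $w_1=0$, $w_2=(1,0)$, $w_3=(0,1)$, and $w_l=0$ for all other phases. Near the point, $\bar u$ is the index $i\le3$ that maximizes $w_i\cdot z'$.

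Let $\psi=\theta(|z'|/s)\zeta(z'')$, where $\theta$ is a cutoff equal to $1$ near $0$ and $\zeta$ is a test function with small support. Consider
$$T_k=\int(w_u-w_{\bar u})\cdot\nabla_{z'}^\perp\psi\,dz .$$
Integrate by parts. The interfaces of $\bar u$ contribute nothing, because their normals are parallel to $w_j-w_i$. For the same reason, the integrand on $S_{ij}$ with $i,j\le3$ is $O(\tau)$. The other interfaces have area $O(\varepsilon^2)$ here, by (14).

By Lemma 7, the total interface area in $\operatorname{supp}\psi$ is $O(s+\varepsilon^2)$. The Cauchy–Schwarz inequality and (14) therefore give
$$\limsup_k|T_k|/\varepsilon_k\lesssim s^{1/2}.$$

On the other hand, Step 2 gives
$$\frac{T_k}{\varepsilon_k}\to\pm\sum_{ij=12,23,31}\int\zeta(z'')\int_0^\infty\frac1s\,\theta'\Big(\frac ts\Big)\,|\nabla(f_j-f_i)|\,h_{ij}\;dt\,dz'',$$
where $t=|z'|$ on $\Sigma_{ij}$. Letting $s\to0$ shows that the traces satisfy $\sum|\nabla(f_j-f_i)|h_{ij}=0$.

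We also have $\sum|\nabla(f_j-f_i)|n_{ij}=0$. The three normals satisfy only one linear relation up to a factor. So these weights are proportional to the $\sigma_{ij}$, and (1) follows. ∎

## 7. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Call $u$ *normalized* if $\|u-\bar u\|\le\|u\circ\iota-\bar u\|$ for all $\iota\in G$. Every competitor close to $\bar u$ can be normalized by an isometry, because only a compact set of isometries is relevant. This changes neither $\Delta$ nor the volumes. By (9), it suffices to prove
$$\Delta(u)\ge c\,(R(u)+W(u))$$
for normalized competitors that are close to $\bar u$ and satisfy the volume constraints.

Suppose this fails. Then there are such competitors $u_k\to\bar u$ with
$$\Delta(u_k)<\varepsilon_k^2/k,\qquad\varepsilon_k^2:=R(u_k)+W(u_k)>0 .$$
Clearly $W(u_k)\to0$. Also $\int|g_{u_k}|\to0$, by (8) and the local integrability of $r^{\alpha-1}$. So (3) gives $R(u_k)\to0$, and Proposition 10 applies.

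By (20), the limit $h$ satisfies the linearized volume constraints. By (3), (18), (19) and Lemma 9,
$$\tfrac12Q(h)\le\liminf\varepsilon_k^{-2}\Delta(u_k)\le0 .$$
Hence $h$ is trivial, say $h=X\cdot n$ with $X$ a generator of $G$.

We claim that $h=0$. Put $\bar u_k=\bar u\circ\exp(-\varepsilon_kX)$. Then $\rho_{\bar u_k}\lesssim\varepsilon_k$, and the rescaled phases of $\bar u_k$ converge to the same subgraphs as those of $u_k$. The splitting in Step 2 of Proposition 10 gives $\|u_k-\bar u_k\|=o(\varepsilon_k)$. Since $u_k$ is normalized, $\|u_k-\bar u\|=o(\varepsilon_k)$. So $h=0$ by (20).

Now (19) shows that $W(u_k)$ and $\int g_{u_k}$ are both $o(\varepsilon_k^2)$. Therefore $R(u_k)/\varepsilon_k^2\to1$, and (3) gives $\Delta(u_k)/\varepsilon_k^2\to1$. This is a contradiction. ∎

**Proof of Corollary 2.** Near the given point, Lemma 9 gives
$$Q(h)\ge c\|\nabla h\|_{L^2}^2-C\int r^{\alpha-2}h^2.$$
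Since $r^\alpha\log^2(2/r)\to0$ as $r\to0$, (17) yields $Q(h)\ge c'\|h\|_{H^1}^2-C'\|h\|_{L^2}^2$.

If $h$ is supported in a ball of radius $s$, Rellich's theorem gives $\|h\|_{L^2}\le o(1)\|h\|_{H^1}$ as $s\to0$. So $Q$ is positive definite on $\mathscr H_D$ for a small closed ball $D$. Apply Theorem 1 with $I=\emptyset$. Every perturbation supported in a concentric ball contained in $D$, of volume at most $\delta$, satisfies $\|u-\bar u\|\le\delta$. ∎

## References

[AFM] E. Acerbi, N. Fusco, M. Morini, *Minimality via second variation for a nonlocal isoperimetric problem*, Comm. Math. Phys. 322 (2013).

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[BCT] M. Bonacini, R. Cristoferi, I. Topaloglu, *A stability inequality for the planar lens partition*, arXiv:2407.21677.

[CLM] M. Cicalese, G. P. Leonardi, F. Maggi, *Sharp stability inequalities for planar double bubbles*, arXiv:1211.3698.

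[FHLS] J. Fischer, S. Hensel, T. Laux, T. M. Simon, *Local minimizers of the interface length functional based on a concept of local paired calibrations*, arXiv:2212.11840.

[FHLS2] J. Fischer, S. Hensel, T. Laux, T. M. Simon, *The local structure of the energy landscape in multiphase mean curvature flow*, arXiv:2003.05478.

[HL] S. Hensel, T. Laux, *The quantitative isoperimetric inequality: A calibration argument*, arXiv:2606.17172.

[KNS] D. Kinderlehrer, L. Nirenberg, J. Spruck, *Regularity in elliptic free boundary problems I*, J. Analyse Math. 34 (1978).

[Le] G. P. Leonardi, *Infiltrations in immiscible fluids systems*, Proc. Roy. Soc. Edinburgh A 131 (2001).

[LeM] G. P. Leonardi, F. Maggi, *Improved convergence theorems for bubble clusters. II*, arXiv:1505.06709.

[LM1] G. Lawlor, F. Morgan, *Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms*, Pacific J. Math. 166 (1994).

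[LM2] G. Lawlor, F. Morgan, *Curvy slicing proves that triple junctions locally minimize area*, J. Differential Geom. 44 (1996).

[MN] E. Milman, J. Neeman, *The Gaussian double-bubble and multi-bubble conjectures*, Ann. of Math. 195 (2022).

[MR] F. Morgan, A. Ros, *Stable constant mean curvature hypersurfaces are area minimizing in small L¹ neighborhoods*, arXiv:0811.3126.

[MX] E. Milman, B. Xu, *Standard bubbles (and other Möbius-flat partitions) on model spaces are stable*, arXiv:2504.11185.

[PP] A. Pluda, M. Pozzetta, *Minimizing properties of networks via global and local calibrations*, Bull. London Math. Soc. 55 (2023).

[T] J. E. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).

[W] B. White, *A strong minimax property of nondegenerate minimal submanifolds*, J. Reine Angew. Math. 457 (1994).

[Z] Y. Zhang, *Sharp quantitative stability of Euclidean double bubbles in all dimensions*, arXiv:2612.00655.
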